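# How Much Does Interaction Help in Local Differential Privacy?

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that every fully interactive $\varepsilon$-locally private protocol with $n$ users and domain size $k$ can be simulated with $(n+\varepsilon n^{3/2})\,\mathrm{polylog}(nk)$ users who each speak once. The exponent $3/2$ is optimal. Hence, for records of polynomial length, fully interactive local privacy is polynomially equivalent to the statistical query model, which answers a question of Joseph, Mao and Roth. We also determine, up to a logarithmic factor, the optimal interactive error of every workload of linear queries. For pairwise and higher-degree statistics, we characterize the interactive sample complexity up to squaring and a logarithmic factor. Under the planted clique conjecture, no such characterization is efficiently computable.

## 1. Introduction

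Each of $n$ users holds an independent record from an unknown distribution $p$ on a set $X$ of size $k\ge2$. Throughout, $0<\varepsilon\le1$ and
$$s=\varepsilon\sqrt n .$$
A protocol is $\varepsilon$-locally differentially private ($\varepsilon$-LDP) if its public transcript is $\varepsilon$-differentially private. In a *sequential* protocol each user speaks once, after seeing the earlier messages. In a *fully interactive* protocol users may speak any number of times.

Ghazi, Kamath, Kumar, Manurangsi and Sealfon [GKKMS] asked for the optimal LDP error of every pairwise statistic, that is, of every quadratic form. They found it, up to logarithms, for non-interactive protocols, by relating it to the factorization-norm characterization of linear queries of Edmonds, Nikolov and Ullman [ENU]. They also showed that a three-round protocol can do better. This leaves open what interaction can achieve, for these problems and in general.

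### Previous results

- Sequential LDP is polynomially equivalent to the statistical query (SQ) model [KLNRS].
- Joseph, Mao, Neel and Roth [JMNR] simulate a fully interactive protocol sequentially with overhead $O(\kappa)$, when the privacy parameters of each user's messages sum to at most $\kappa\varepsilon$. Even simple protocols have $\kappa=\Omega(k)$, which is exponential in the record length. They also separate the two models by a factor of about $\sqrt n$, using exponentially long records.
- Joseph, Mao and Roth [JMR] prove an exponential separation, again with very long records. They leave open what can be learned with full interaction.
- For sequential protocols, general characterizations are known through SQ complexity [GHRU, F] and the decision-estimation coefficient [CR]. They lose polynomial factors, or the logarithm of the size of a class of hypotheses.
- Lower bounds under full interaction are known for particular estimation and testing problems [DR, JMNR].

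To my knowledge, no general simulation polynomial in $n$ and $\log k$ was known.

### New results

**Theorem 1 (simulation).** Let $0<\beta<1/2$. For every fully interactive $\varepsilon$-LDP protocol with $n$ users there is a sequential $\varepsilon$-LDP protocol with
$$O\!\left(\beta^{-1}\,(n+\varepsilon n^{3/2})\,\log^{O(1)}(nk/\beta)\right)$$
users whose output, for every $p$, is within total variation distance $\beta$ of the original transcript.

The bound does not depend on the number of rounds or on the message lengths. Some dependence on $k$ is necessary by [JMR]. The term $\varepsilon n^{3/2}$ is optimal up to logarithms, already on domains of polynomial size.

**Theorem 2 (tightness).** For large $d$ there is an estimation problem with $k\le d^{10}$ that a fully interactive $\varepsilon$-LDP protocol solves with probability $0.99$ using $O(d^2\log^3 d/\varepsilon^2)$ users. Every sequential $\varepsilon$-LDP protocol with at most $d^3/(18\varepsilon^2)$ users solves it with probability $o(1)$.

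Combining Theorem 1 with [KLNRS] answers the question of [JMR].

**Corollary 3.** Fix $\varepsilon$. A statistical task on $D$-bit records is solvable by fully interactive LDP with $\mathrm{poly}(D)$ users if and only if it is solvable with $\mathrm{poly}(D)$ statistical queries of tolerance $1/\mathrm{poly}(D)$. Each direction loses an arbitrarily small constant in success probability.

**Linear queries.** Let $\Delta$ be the set of distributions on $X$. A workload $W$ is a set of $N$ functions $f:X\to\mathbb R$. As in [GKKMS], the error of a protocol is the largest root mean square error of its estimate of $\langle f,p\rangle$, over $f\in W$ and $p\in\Delta$. Let $e_{\rm full}$ and $e_{\rm seq}$ be the optimal errors in the two models.

For a matrix $A$, the factorization norm $\gamma_2(A)$ is the least value of $\max_f\|u_f\|_2\cdot\max_x\|v_x\|_2$ over representations $A_f(x)=\langle u_f,v_x\rangle$. Define
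$$\Gamma(W,s)=\sup_{q\in\Delta}\ \inf\ \big(\alpha+\gamma_2(A)/s\big).$$
The infimum is over matrices $A$ with a row $A_f$ for each $f\in W\cup(-W)$, and reals $c_f$ and $\alpha$, such that
$$A_f+c_f\ge f\ \text{ pointwise},\qquad \langle A_f+c_f-f,\;q\rangle\le\alpha. \tag{1}$$

**Theorem 4.** For every workload,
$$\Gamma(W,s)/16\le e_{\rm full}\le e_{\rm seq}\le O\!\left(\sqrt{\log(2N(s+1))}\right)\Gamma(W,s).$$

The non-interactive characterization of [ENU] uses *uniform* approximation by a matrix of small $\gamma_2$. Interaction replaces it with one-sided approximation on average.

**Pairwise and higher-degree statistics.** A *query distribution* $G$ is a distribution on $[-1,1]^X$. Write $\|u\|_G^2=\mathbb E_{g\sim G}\langle g,u\rangle^2$. For continuous $F:\Delta\to\mathbb R$, such as the mean of any U-statistic, define
$$\omega_F(t)=\sup_q\ \inf_G\ \sup\{|F(p)-F(q)|:\|p-q\|_G\le t\}.$$
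Let $\alpha_{\rm full}$ and $\alpha_{\rm seq}$ be the optimal errors achievable for $F(p)$ with probability $3/4$.

**Theorem 5.** $\ \tfrac12\,\omega_F\!\left(\tfrac1{3s}\right)\le\alpha_{\rm full}\le\alpha_{\rm seq}\le\omega_F\!\left(40(\ln k)^{1/4}/\sqrt s\right).$

Sequential bounds of this kind are in the spirit of [F, CR]. The new point is that the same quantity governs full interaction.

**Theorem 6.** Consider estimating $p^TWp$ to within $1/8$, with probability $3/4$, for a symmetric $k\times k$ sign matrix $W$.

1. For infinitely many $k$, some $W$ requires $\Omega(\sqrt k/\varepsilon^2)$ users, even with full interaction.
2. For almost every $W$, $O(\log^3k/\varepsilon^2)$ users and two rounds suffice.
3. Suppose planted cliques of size $k^{1/3}$ in $G(k,1/2)$ cannot be detected in randomized polynomial time. Then, for $\varepsilon=1$, no polynomial-time algorithm maps $W$ to a number between $n^*$ and $(n^*\log k)^{O(1)}$, where $n^*$ is the sample complexity in either interactive model.

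Part 1 shows that the dependence on $\gamma_2(W)$ in the interactive algorithm of [GKKMS] cannot be removed. Part 3 contrasts with their non-interactive characterization, which is a semidefinite program.

All upper bounds concern sample complexity, and I make no claim about running time. Unlike Theorems 1 and 4, Theorem 5 leaves a polynomial gap.

## 2. The model and two information inequalities

A protocol is a finite rooted tree whose leaves are the transcripts. Each internal node has an owner $i\in[n]$, who moves to a child $v'$ with a probability $K(v'\mid x)$ depending on her record $x$. Public coins select a tree at random, and each tree must be private.

Let $\ell_i^v(x)$ be the product of user $i$'s transition probabilities on the path to $v$. The probability of reaching $v$ is
$$P_p(v)=\prod_i\langle\ell_i^v,p\rangle .$$
After unreachable nodes are deleted, $\varepsilon$-LDP says exactly that
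$$0<\ell_i^v(x)\le e^\varepsilon\ell_i^v(x')\qquad\text{for all }i,v,x,x'. \tag{2}$$

For $g\in[-1,1]^X$, *asking $g$* means that a user sends a random sign with mean $\varepsilon g(x)/4$. This is $\varepsilon$-DP.

**Lemma 7.** For every $\varepsilon$-LDP protocol and every $q$, there is a query distribution $G$ such that, for all $p$,
$$\mathrm{KL}(P_q\|P_p)\le3s^2\|p-q\|_G^2 .$$

*Proof.* Draw a transcript $\tau\sim P_q$. Put $h_i=\ell_i^\tau/\langle\ell_i^\tau,q\rangle-1$ and $z_i=\langle h_i,p-q\rangle$. By (2), $|h_i|\le e^\varepsilon-1\le\sqrt3\,\varepsilon$ and $z_i\ge e^{-1}-1$.

The variable $1+z_i$ is the likelihood ratio of the experiment in which only user $i$ is drawn from $p$. Hence $\mathbb Ez_i=0$. Since $\ln(1+z)\ge z-z^2$ for $z\ge-2/3$,
$$\mathrm{KL}(P_q\|P_p)=-\sum_i\mathbb E\ln(1+z_i)\le\sum_i\mathbb Ez_i^2 .$$
Let $G$ be the law of $h_i/(\sqrt3\,\varepsilon)$ for a uniform $i$. ∎

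The next lemma says that a transcript carries only $O(s\sqrt{\log k})$ bits of information about $p$. It combines Maurey's sampling argument with the mixture bound of Yang and Barron [YB].

**Lemma 8.** For every $\varepsilon$-LDP protocol there is a mixture $Q$ of the laws $P_q$ such that $\mathrm{KL}(P_p\|Q)\le12s\sqrt{\ln k}$ for all $p$.

*Proof.* If $s\le\sqrt{\ln k}$, take any $Q=P_q$. Lemma 7 gives the bound $12s^2$.

Otherwise let $m=\lceil s/\sqrt{\ln k}\rceil$. Let $Q$ be the average of $P_{\hat p}$ over the empirical distributions $\hat p$ of all $k^m$ sequences of length $m$. Apply Lemma 7 with reference distribution $p$, obtaining $G$. A sequence drawn i.i.d. from $p$ satisfies $\mathbb E\|\hat p-p\|_G^2\le1/m$, so some sequence has $\mathrm{KL}(P_p\|P_{\hat p})\le3s^2/m$. Since $Q\ge k^{-m}P_{\hat p}$,
$$\mathrm{KL}(P_p\|Q)\le m\ln k+3s^2/m\le5s\sqrt{\ln k}.\qquad∎$$

## 3. Proof of Theorem 1

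The simulator builds the transcript in phases. In each phase it drafts a continuation from the known law $Q$. It uses fresh users to cut the draft just as $Q$ begins to differ from $P_p$, and it corrects the difference by rejection sampling. A phase costs about $n$ users, and Lemma 8 limits the number of phases to about $1+s$.

This outline follows interactive compression [BBCR]. The difficulty here is that nobody knows $p$. Both the cut and the likelihood ratio must be obtained privately from about $n$ samples.

### 3.1 Tools

It suffices to treat one tree.

**Lemma 9 (small steps).** For any $\eta>0$, at the cost of an arbitrarily small total variation error, we may assume that $K(v'\mid x)\le(1+\eta)K(v'\mid x')$ for all $v',x,x'$.

*Proof.* Split messages into bits, which preserves (2). Suppose a bit equals $1$ with probability $\kappa(x)\in(0,1)$. For a large even $H$, put
$$h_j(x)=\tfrac jH\kappa(x)+(1-\tfrac jH)(1-\kappa(x)).$$
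In place of the bit, the owner announces a walk on $\{0,\dots,H\}$ started at $H/2$. It moves from $j$ to $j\pm1$ with probability $h_{j\pm1}(x)/(2h_j(x))$, and stops at $0$ or $H$.

A path of length $t$ ending at $j$ has probability $2^{1-t}h_j(x)$. So the walk stops at $H$ with probability $\kappa(x)$. Each intermediate likelihood is a nonnegative combination of the two original ones, so (2) persists. As $H\to\infty$, the transition probabilities tend uniformly to $1/2$. Finally, truncate the tree at a sufficiently large depth. ∎

**Lemma 10 (a causal randomizer).** Let $r\ge1$, $B>0$ and $\theta=\varepsilon/(16B\sqrt r)$. There is an $\varepsilon$-DP map from $y\in\mathbb R^J$ to $z\in\{\pm1\}^J$ such that, for each $j$:

1. the law of $(z_1,\dots,z_j)$ depends only on $(y_1,\dots,y_j)$, and not on $J$;
2. if $y_1^2+\dots+y_j^2\le B^2$, then $|\mathbb Ez_j/\theta-y_j|\le Be^{-r}$.

*Proof.* Given $z$, define $S_0=0$ and $S_j=S_{j-1}+z_jc_j$. Here $c_j=\theta y_j$ if $|S_{j-1}|+\theta|y_j|\le\varepsilon/4$, and $c_j=0$ otherwise. Output $z$ with probability $2^{-J}(1+S_J)$.

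Under uniform $z$, the sequence $S$ is a martingale bounded by $\varepsilon/4$. So this rule defines an $\varepsilon$-DP distribution. Its first $j$ coordinates have law $2^{-j}(1+S_j)$, and $\mathbb Ez_j=\mathbb E_{\rm unif}\,c_j$.

In case 2, a truncation by step $j$ requires a partial sum of $\sum_{i\le j}\theta y_iz_i$ to exceed $\varepsilon/8$ in absolute value. Under uniform $z$, the maximal Hoeffding inequality bounds this probability by $2e^{-2r}\le e^{-r}$. ∎

**Lemma 11.** Let $r\ge2$. All martingales below start at $0$.

(a) Let $Z_1,\dots,Z_n$ be martingales bounded by $b$ in absolute value. Suppose that at each step only one of them moves, and that its index is determined by the past. Then $\sup_t|\sum_iZ_i^t|$ is $O(rb\sqrt n)$, both in $L_r$ norm and with probability $1-2e^{-r}$.

(b) Let $f$ be a real martingale and $g$ a Hilbert-space-valued martingale, with $\|g_t-g_{t-1}\|\le|f_t-f_{t-1}|$ for $t\le T$. Then $\sup_t\|g_t\|\le er\|f_T\|_{L_r}$ with probability $1-e^{-r}$.

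*Proof.* (a) For either sign, $\prod_i(1\pm Z_i^t/(2b\sqrt n))$ is a nonnegative martingale of mean $1$. It is at least $\exp(\pm\sum_iZ_i^t/(2b\sqrt n)-1/4)$. So the supremum exceeds $b\sqrt n(2y+1/2)$ with probability at most $2e^{-y}$, for every $y>0$.

(b) Burkholder's differential subordination theorem [Bu] states that $\|g_T\|_{L_r}\le(r-1)\|f_T\|_{L_r}$. Apply Doob's maximal inequality. ∎

### 3.2 The simulator

Let $C_0$ be a large absolute constant, and set
$$r=\lceil C_0\ln(nk/\beta)\rceil,\quad \delta=r^{-3},\quad B=r^3s,\quad\theta=\frac{\varepsilon}{16B\sqrt r},\quad m=r^{17}n .$$
In this section, constants in $O(\cdot)$ do not depend on $C_0$.

Apply Lemma 9 with $\eta=\delta/10$ and error $\beta/3$. Pad the tree so that all leaves have the same depth, and take $Q$ from Lemma 8. Each transition probability $Q(v'\mid v)$ is a convex combination of the numbers $K(v'\mid x)$. Therefore
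$$|K(v'\mid x)/Q(v'\mid v)-1|\le\delta/10. \tag{3}$$
Fix $x_0\in X$, and write $f^\circ=f-f(x_0)$ for any function $f$ on $X$.

The first phase starts at the root. A phase starting at a node $v_0$ repeats the following three steps, with fresh users and coins, until it accepts a node. The next phase starts at that node. The simulation ends when a leaf is accepted.

**Step 1: draft.** Draw a path $v_0,v_1,\dots,v_T$ to a leaf from $Q(\cdot\mid v_0)$. Define public functions $w_i^t$ as follows. Start with $w_i^0=\ell_i^{v_0}/\max_x\ell_i^{v_0}(x)$. If $i$ owns $v_{t-1}$, put
$$w_i^t(x)=w_i^{t-1}(x)\,K(v_t\mid x)/Q(v_t\mid v_{t-1}).$$
Otherwise put $w_i^t=w_i^{t-1}$. Thus $w_i^t$ is proportional to $\ell_i^{v_t}$. Set
$$D_i^t=w_i^t-w_i^0,\qquad\Phi^t=\sum_iD_i^t .$$

**Step 2: cut.** Define *checkpoints* $0=t_0<t_1<\cdots$. Here $t_j$ is the first $t>t_{j-1}$ with $\|\Phi^t-\Phi^{t_{j-1}}\|_\infty\ge\delta$, or $T$ if there is none.

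As in the binary tree mechanism [DNPR], let $j^-$ be $j$ with its lowest nonzero binary digit cleared. Put $\phi_j=\Phi^{t_j}-\Phi^{t_{j^-}}$. Each of $m$ users applies Lemma 10 to the vector $(\phi_j^\circ(x))_{j\ge1}$. Let $\bar z$ be the average report, and set
$$\hat M_0=0,\qquad \hat M_j=\hat M_{j^-}+\phi_j(x_0)+\bar z_j/\theta .$$
Let $\rho$ be the first checkpoint $t_j$ with $|\hat M_j|\ge2\delta$, or $T$ if there is none.

**Step 3: accept or reject $v_\rho$.** The following procedure produces a random number $\Lambda\in[-1,1]$.

- For each $i$, draw $\xi$ uniformly from $[0,1]$ and put $w=w_i^0+\xi D_i^\rho$. Fresh users send a bit equal to $1$ with probability $w(x)/(2\max w)$, until the first $1$. Let $Y_i$ be the number of users consumed, divided by $2\max w$.
- Put $\psi=\sum_iY_iD_i^\rho$. If $\|\psi^\circ\|_\infty>B$, return $0$.
- Otherwise ask $m$ users the query $\psi^\circ/B$. Let $\Lambda'$ be $\psi(x_0)$ plus $4B/\varepsilon$ times their average answer. Return $\Lambda'$ clipped to $[-1,1]$.

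Generate a Poisson(2) number of independent copies $\Lambda_1,\Lambda_2,\dots$ of $\Lambda$. Accept $v_\rho$ with probability $\prod_l(1+\Lambda_l)/2$.

Step 3 uses the private acceptance bit of [JMNR] and the Poisson estimator of [BPRF]. Feeding the noisy coefficients $Y_i$ into a single second query adapts the two-round reduction for quadratic forms in [GKKMS]. This is what keeps the cost near $n$.

**Privacy and cost.** By (2), the probability $w(x)/(2\max w)$ lies in $[e^{-\varepsilon}/2,1/2]$. So that bit is $\varepsilon$-DP, and each $Y_i$ consumes at most $2e$ users in expectation. Every user sends a single $\varepsilon$-DP message.

Given $v_\rho=v$, the acceptance probability is
$$A(v)=\exp(\mathbb E\Lambda-1)\ge e^{-2}. \tag{4}$$
Hence a phase uses $O(m)$ users in expectation, whatever its starting node.

### 3.3 Analysis of one phase

Fix $p$ and $v_0$. Probabilities in this subsection refer to one attempt. Define
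$$a_i^t=\langle w_i^t,p\rangle,\qquad d_i^t=a_i^t-a_i^0,\qquad M_t=\sum_id_i^t=\langle\Phi^t,p\rangle .$$
Then $a_i^0\in[1/e,1]$, and the likelihood ratio of the draft is
$$L_t:=\frac{P_p(v_t\mid v_0)}{Q(v_t\mid v_0)}=\prod_i\frac{a_i^t}{a_i^0}.$$
The processes $w_i^t(x)$, $a_i^t$, $M_t$ and $L_t$ are martingales. At each step, $w_i$ and $a_i$ change only for the owner $i$.

By Lemma 10(1), the probability $\pi(v)$ of cutting at $v$ is the same for every draft through $v$. So $\rho$ is a randomized stopping time, and $\pi$ sums to $1$ along each path from $v_0$ to a leaf. Define the *proposal* and *target* distributions
$$\tilde Q(v)=Q(v\mid v_0)\pi(v),\qquad\tilde P(v)=P_p(v\mid v_0)\pi(v).$$
The cut node $v_\rho$ has law $\tilde Q$.

Let $\sigma$ be the first $t$ with $|M_t|>5\delta$ or $\max_ia_i^t>2$, or $T$ if there is none. For $1\le t\le\sigma$, (2) and (3) give
$$w_i^t\le3e,\qquad\|(D_i^t)^\circ\|_\infty\le10\varepsilon,\qquad\|\Phi^t-\Phi^{t-1}\|_\infty\le\delta,\qquad|M_t|\le6\delta. \tag{5}$$

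For a suitable absolute constant $C$, call $v_t$ *good* if
$$\|d^t\|_2\le Cr^{-2},\qquad|\ln L_t|\le\tfrac14,\qquad\Big\|\sum_i(D_i^t)^\circ/a_i^0\Big\|_\infty\le Crs .$$
Let $\mathcal E$ be the event that all three of the following hold:

- $v_t$ is good for every $t\le\sigma$;
- $\rho\le\sigma$;
- $\rho=T$ or $|M_\rho|\ge\delta$.

**Claim 12.** $\Pr(\mathcal E^c)=O(kre^{-r})$.

*Proof.* Each bound below fails with probability $O(kre^{-r})$.

*Goodness.* Apply Lemma 11(b) with $f_t=M_{t\wedge\sigma}$, which is bounded by $6\delta$. Take for $g$ first the stopped vector $d^t$, and then the stopped scalar $e^{-1}\sum_id_i^t/a_i^0$. Both are $O(r\delta)=O(r^{-2})$ for all $t\le\sigma$. Hence
$$\ln L_t=\sum_id_i^t/a_i^0+O(\|d^t\|_2^2)=O(r^{-2}).$$
The third condition for goodness follows from (5), Lemma 11(a) and a union bound over $x$.

*Few checkpoints.* Let $J$ be the number of checkpoints in $(0,\sigma]$. Each of them, except possibly $T$, changes $\Phi$ by at least $\delta$ in $\ell_2$ norm. Martingale increments are orthogonal, so
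$$\delta^2\,\mathbb E(J-1)\le\mathbb E\|\Phi^\sigma\|_2^2=\sum_{x,i}\mathbb E\,D_i^\sigma(x)^2=O(kn).$$
Thus $\mathbb EJ\le e^r$, and Markov's inequality gives $J\le e^{2r}<2^{3r}$.

*Short vectors.* Fix $x$ and $0\le h<3r$. Sample the martingale $(\Phi^{t\wedge\sigma})^\circ(x)$ at the stopping times $t_0,t_{2^h},t_{2\cdot2^h},\dots$, taking $t_j=T$ after the last checkpoint. Its increments include $\phi_j^\circ(x)$ for every $j\le J$ whose lowest nonzero digit is $2^h$. Its final value has $L_r$ norm $O(rs)$, by (5) and Lemma 11(a).

Apply Lemma 11(b) to the vector that records each increment in its own coordinate. It shows that the increments have $\ell_2$ norm $O(r^2s)$. Summing over $h$ gives, for all $x$,
$$\sum_{j\le J}\phi_j^\circ(x)^2=O(r^5s^2)\le B^2 .$$

*Accurate estimates.* Condition on such a draft. For $j\le J$, Lemma 10(2) shows that $\bar z_j/\theta$ estimates $\langle\phi_j^\circ,p\rangle$ with bias at most $Be^{-r}\le\delta/(8r)$. Since $\theta^{-2}=256r^7n$, Hoeffding's inequality bounds the probability of a further deviation $\delta/(8r)$ by $2e^{-\Omega(r^2)}$. Take a union bound over $j\le J$. Each $\hat M_j$ is a sum of at most $3r$ estimates, so
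$$|\hat M_j-M_{t_j}|\le\delta\qquad\text{for all }j\le J .$$

*The cut.* Put $t=\min(\rho,\sigma)$, and let $t_j$ be the last checkpoint strictly before $t$. The draft was not cut at $t_j$, so $|M_{t_j}|\le3\delta$. The definition of checkpoints and (5) then give $|M_t|\le5\delta$. Goodness gives $\max_i a_i^t\le2$. So $t=\sigma$ is possible only when $\sigma=T$, which proves $\rho\le\sigma$. If $\rho<T$, the accuracy of the estimate at $\rho$ gives $|M_\rho|\ge\delta$. ∎

**Claim 13.** If $v=v_\rho$ is good, then $eA(v)=L_\rho\big(1+O(\sqrt k\,e^{-r/2})\big)$.

*Proof.* Condition on $v$ and drop the superscript $\rho$. The $Y_i$ are independent. They have uniformly bounded subexponential norms, because $\max w\ge\langle w,p\rangle=a_i^0+\xi d_i\ge1/4$. Their means are
$$H_i=\int_0^1\frac{d\xi}{a_i^0+\xi d_i}=\frac1{a_i^0}+O(|d_i|).$$
Since $H_id_i=\ln(1+d_i/a_i^0)$, the variable $\langle\psi,p\rangle=\sum_iY_id_i$ has mean exactly $\ln L$. Its variance is $O(\|d\|_2^2)$. By Bernstein's inequality it is within $O(r\|d\|_2)\le1/4$ of its mean, with probability $1-2e^{-r}$.

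Next, write
$$\psi^\circ=\sum_i\frac{D_i^\circ}{a_i^0}+\sum_i\Big(H_i-\frac1{a_i^0}\Big)D_i^\circ+\sum_i(Y_i-H_i)D_i^\circ .$$
In sup norm, the first sum is $O(rs)$ by goodness. The second is $O(s\|d\|_2)$ by (5) and Cauchy–Schwarz. The third is $O(rs)$ with probability $1-2ke^{-r}$, by Bernstein's inequality. So $\|\psi^\circ\|_\infty\le B$ with that probability.

For the analysis, set $\Lambda'=\langle\psi,p\rangle$ when $\|\psi^\circ\|_\infty>B$. Given any $\psi$, the variable $\Lambda'$ then has mean $\langle\psi,p\rangle$ and variance at most $1$. By Hoeffding's inequality it is within $1/4$ of that mean with probability $1-e^{-r}$. Hence
$$\mathbb E\Lambda'=\ln L,\qquad\mathbb E\Lambda'^2=O(1),\qquad\Pr(\Lambda\ne\Lambda')=O(ke^{-r}).$$
Cauchy–Schwarz gives $|\mathbb E\Lambda-\ln L|=O(\sqrt k\,e^{-r/2})$. Now apply (4). ∎

**Claim 14.** The node accepted in a phase has a law within total variation $e^{-r/3}$ of $\tilde P$. Moreover, if $\tilde P$ gives the leaves mass at most $1/2$, then $\mathrm{KL}(\tilde P\|\tilde Q)\ge\delta^2/768$.

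*Proof.* Let $\rho'$ be the minimum of $\rho$, $\sigma$ and the first time that $L_t\notin(1/2,2)$. Then $L_{\rho'}\le3$ by (3), and $\rho'=\rho$ on $\mathcal E$. Optional stopping gives $\mathbb EL_\rho=\mathbb EL_{\rho'}=1$. Therefore
$$\mathbb E[L_\rho\mathbf 1_{\mathcal E^c}]=\mathbb E[L_{\rho'}\mathbf 1_{\mathcal E^c}]\le3\Pr(\mathcal E^c). \tag{6}$$
So the nodes that are not good have mass $O(kre^{-r})$ under both $\tilde Q$ and $\tilde P$. Together with Claim 13, this gives
$$\sum_v|eA(v)\tilde Q(v)-\tilde P(v)|=O(kre^{-r/2}).$$
The accepted node has law proportional to $A\tilde Q$, which proves the first statement.

For the second, use Jensen's inequality and the bound $y\ln y-y+1\ge(y-1)^2/6$ on $(0,3]$:
$$\mathrm{KL}(\tilde P\|\tilde Q)=\mathbb E[L_\rho\ln L_\rho]\ge\mathbb E[L_{\rho'}\ln L_{\rho'}]\ge\tfrac16\mathbb E(L_{\rho'}-1)^2 .$$
If $t\le\rho'$ and $i$ owns $v_{t-1}$, then
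$$|M_t-M_{t-1}|=\frac{a_i^{t-1}}{L_{t-1}}\,|L_t-L_{t-1}|\le4|L_t-L_{t-1}|.$$
By orthogonality of increments,
$$\mathbb E(L_{\rho'}-1)^2\ge\tfrac1{16}\mathbb EM_{\rho'}^2\ge\tfrac1{16}\delta^2\Pr(\mathcal E,\ \rho<T).$$
By hypothesis $\mathbb E[L_\rho\mathbf 1_{\rho<T}]\ge1/2$. The right side of (6) is at most $1/4$, and $L_\rho\le2$ on $\mathcal E$. Hence $\Pr(\mathcal E,\ \rho<T)\ge1/8$. ∎

### 3.4 Counting the phases

Consider the *ideal* process, in which each phase draws its node exactly from $\tilde P$. Each ideal phase runs the process $P_p$ up to a stopping time, and advances by at least one step. So the final leaf has law exactly $P_p$.

The log-likelihood ratios of the phases add up to that of the leaf. Therefore
$$\mathbb E\sum_{\text{phases}}\mathrm{KL}(\tilde P\|\tilde Q)=\mathrm{KL}(P_p\|Q)\le12s\sqrt{\ln k}.$$
Only one phase ends at a leaf. So, in expectation, at most two phases give the leaves mass more than $1/2$. By Claim 14, the expected number of phases is at most
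$$R=O(1+s\sqrt{\ln k}/\delta^2)=O((1+s)r^7).$$

Couple the real and ideal processes phase by phase. They ever disagree with probability at most $Re^{-r/3}\le\beta/3$. The real phases begun before any disagreement use $O(Rm)$ users in expectation. Aborting after $O(Rm/\beta)$ users therefore adds error at most $\beta/3$. Lemma 9 accounts for the remaining $\beta/3$.

Finally, $Rm=O((n+\varepsilon n^{3/2})r^{24})$. This proves Theorem 1. ∎

## 4. Proof of Theorem 2

The construction combines pointer jumping [JMNR] with masked parity [KLNRS].

Let $b=\lceil8\log_2d\rceil$. Put $a_0=0$, and let the secrets $a_1,\dots,a_d\in\mathbb F_2^b$ be independent and uniform. A record is $(j,l,z,y)$, where $(j,l,z)$ is uniform in $[d]\times[b]\times\mathbb F_2^b$ and
$$y=a_{j-1}\cdot z+a_{j,l}\in\mathbb F_2 .$$
The task is to output $a_d$. The domain has size $2db2^b\le d^{10}$.

**A fully interactive protocol.** Process the pairs $(j,l)$ in lexicographic order. At $(j,l)$, a user whose record begins with $(j,l)$ sends a sign with mean $(\varepsilon/4)(-1)^{y+\hat a_{j-1}\cdot z}$. Here $\hat a_{j-1}$ is the estimate already obtained. All other users send uniform signs.

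For a complete transcript, each likelihood $\ell_i(x)$ equals $2^{-db}(1\pm\varepsilon/4)$. So the protocol is $\varepsilon$-LDP. If $\hat a_{j-1}$ is correct, the signs have mean $(-1)^{a_{j,l}}\varepsilon/(4db)$. Apply Hoeffding's inequality and a union bound to the run that always uses the correct $a_{j-1}$. With $O(d^2b^2\log(db)/\varepsilon^2)$ users, all majority votes are correct with probability $0.99$, and then the actual run coincides with it.

**The sequential lower bound.** Let $K$ be an $\varepsilon$-DP randomizer, and write $K_o=K(o\mid\cdot)$ for an output $o$. For a fixed record $x_0$,
$$\chi^2(Kp\|Kq)\le e\sum_oK_o(x_0)\Big\langle\frac{K_o}{K_o(x_0)}-1,\;p-q\Big\rangle^2\le9\varepsilon^2\|p-q\|_{G_K}^2. \tag{7}$$
The query distribution $G_K$ depends only on $K$.

Let $p^{(j)}$ be the record distribution modified so that $y$ is uniform whenever the first coordinate exceeds $j$. It depends only on $a_1,\dots,a_j$, and $p^{(d)}$ is the true distribution. For $g\in[-1,1]^X$, put
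$$\hat g_{j,l}(a)=\mathbb E_{z,y\text{ uniform}}\;g(j,l,z,y)(-1)^{y+a\cdot z}.$$
Direct calculation and Parseval's identity give
$$\langle g,p^{(j)}-p^{(j-1)}\rangle=\frac1{db}\sum_l(-1)^{a_{j,l}}\hat g_{j,l}(a_{j-1}),\qquad\sum_a\hat g_{j,l}(a)^2\le1. \tag{8}$$

Divide the users, in speaking order, into $d$ epochs of $m=\lfloor d^2/(9\varepsilon^2)\rfloor$ users each. In the *hybrid* experiment, the users of epoch $j$ are drawn from $p^{(j)}$. The *$j$-th null* experiment is the same through epoch $j-1$, but draws epoch $j$ from $p^{(j-1)}$. In it, $a_j,\dots,a_d$ are independent of the transcript through epoch $j$.

By (8), $\|p^{(j)}-p^{(j-1)}\|_G\le1/d$ for every $G$. By (7), the likelihood ratio of the hybrid to the $j$-th null, through epoch $j$, has second moment at most $(1+9\varepsilon^2/d^2)^m\le e$. So every $[0,1]$-valued function $Z$ of the secrets and that transcript satisfies
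$$\mathbb E_{\rm hybrid}Z\le\sqrt{e\,\mathbb E_{\rm null}Z}. \tag{9}$$

Consider a user in epoch $j$ whose randomizer is $K$. By (8) and Jensen's inequality,
$$\|p^{(d)}-p^{(j)}\|_{G_K}^2\le Z:=\frac1{db}\sum_{j'>j}\sum_l\mathbb E_{g\sim G_K}\,\hat g_{j',l}(a_{j'-1})^2 .$$
By (8) again, $\mathbb E_{\rm null}Z\le2^{-b}$. The chain rule, (7) and (9) now bound the divergence between the joint laws of secrets and transcript:
$$\mathrm{KL}(\text{hybrid}\,\|\,\text{true})\le9\varepsilon^2dm\sqrt{e2^{-b}}\le\sqrt e/d .$$
By (9) with $j=d$, the protocol outputs $a_d$ in the hybrid with probability at most $\sqrt{e2^{-b}}$. By Pinsker's inequality, its true success probability is $o(1)$. Since $dm\ge d^3/(18\varepsilon^2)$, the theorem follows. ∎

## 5. Proofs of Theorems 4 and 5

### Lower bounds

Fix a fully interactive protocol and a distribution $q$, and take $G$ from Lemma 7. If $\|p-q\|_G\le1/(3s)$, Pinsker's inequality gives $\mathrm{TV}(P_p,P_q)<1/2$. Suppose an estimate of $F$ has error at most $\alpha$ with probability $3/4$ under both laws. Then some outcome is accurate for both, so $|F(p)-F(q)|\le2\alpha$. This is the lower bound of Theorem 5.

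Now suppose that the protocol answers $W$ with root mean square error $a$. By Chebyshev's inequality we may take $\alpha=2a$ above. Shrinking $p$ toward $q$ then shows that, for all $p\in\Delta$ and $f\in W\cup(-W)$,
$$\langle f,p-q\rangle\le4a+12as\,\|p-q\|_G .$$

Let $S=(\mathbb E_G\,gg^T)^{1/2}$. Its columns have norm at most $1$, and $\|u\|_G=\|Su\|_2$. The last inequality says that
$$\max_{p\in\Delta}\ \min_{\|h\|_2\le12as}\langle f-Sh,\;p-q\rangle\le4a .$$
By the minimax theorem, a single vector $h_f$ works for all $p$. Put
$$A_f=Sh_f,\qquad c_f=4a+\langle f-A_f,q\rangle .$$
Taking $p$ to be a point mass verifies (1) with $\alpha=4a$. Also $\gamma_2(A)\le12as$. Hence $\Gamma(W,s)\le16a$.

### Upper bounds

We use a greedy protocol in the spirit of information-directed sampling [RV]. Fix a finitely supported prior on a pair $(p,\lambda)$, where $\lambda$ is a *label*. Given the history so far, define
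$$q=\mathbb E[p],\qquad u_\lambda=\mathbb E[p\mid\lambda]-q,\qquad V=\max_{g\in[-1,1]^X}\mathbb E_\lambda\langle g,u_\lambda\rangle^2 ,$$
with expectations under the posterior. Ask the next user a maximizing $g$, which can be taken in $\{\pm1\}^X$. Stop after a uniformly random number of users from $\{0,\dots,n-1\}$, and output the current $q$.

By Pinsker's inequality, each answer has conditional mutual information at least $\varepsilon^2V/32$ with $\lambda$. Let $\tau$ be the transcript of all $n$ steps. By the chain rule, the value of $V$ at the stopping time satisfies
$$\mathbb EV\le32\,I(\lambda;\tau)/s^2. \tag{10}$$

It suffices to bound the expected loss for each finitely supported prior on instances. Indeed, the protocols used consist of one of finitely many query trees, with outputs in $\Delta$. They form a compact set on which our losses are lower semicontinuous. The minimax theorem then supplies one public-coin protocol that works for all instances.

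**Theorem 5.** Take $\lambda=p$. Lemma 8 gives $I(p;\tau)\le12s\sqrt{\ln k}$. For any $G$ chosen as a function of $q$, (10) gives
$$\mathbb E\|p-q\|_G^2\le\mathbb EV\le384\sqrt{\ln k}/s .$$
So $\|p-q\|_G\le40(\ln k)^{1/4}/\sqrt s$ with probability at least $3/4$. Choose $G$ to approach the infimum in the definition of $\omega_F$, and estimate $F(p)$ by $F(q)$. ∎

**Theorem 4.** Write $\Gamma=\Gamma(W,s)$. Applying (1) with $q$ the point mass at $x'$ gives $f(x)-f(x')\le\alpha+2\gamma_2(A)$. So the range of each $f$ has length at most $(2s+1)\Gamma$. If $\Gamma=0$, all queries are constant and there is nothing to prove.

An instance is now a pair $(p,f)$. The key choice is to label it by one query and its rounded answer:
$$\lambda=\big(f,\ \lfloor\langle f,p\rangle/\Gamma\rfloor\big).$$
Then $I(\lambda;\tau)\le\ln(N(2s+3))$. Put $y_\lambda=|\langle f,u_\lambda\rangle|$. The label fixes $\langle f,p\rangle$ to within $\Gamma$, so
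$$|\langle f,p-q\rangle|\le\Gamma+y_\lambda .$$

Condition on the history. Choose $A,c,\alpha$ satisfying (1) at $q$, with $\alpha+\gamma_2(A)/s\le2\Gamma$. Let $f_\lambda\in\{f,-f\}$ satisfy $\langle f_\lambda,u_\lambda\rangle=y_\lambda$. Since $q+u_\lambda$ is a probability distribution, (1) gives
$$y_\lambda\le\alpha+\langle A_{f_\lambda},u_\lambda\rangle .$$

Grothendieck's inequality states that, for any matrices $U$ and $A$,
$$\sum_{\lambda,x} U_{\lambda x}A_{\lambda x}\le2\gamma_2(A)\max_{g\in\{\pm1\}^X}\sum_\lambda\Big|\sum_xU_{\lambda x}g(x)\Big| .$$
Apply it with $U_{\lambda x}=\Pr(\lambda)\,y_\lambda u_\lambda(x)$, and then apply Cauchy–Schwarz:
$$\mathbb Ey_\lambda^2\le\alpha\,\mathbb Ey_\lambda+2\gamma_2(A)\max_g\mathbb E\big[y_\lambda|\langle g,u_\lambda\rangle|\big]\le(\mathbb Ey_\lambda^2)^{1/2}\big(\alpha+2\gamma_2(A)\sqrt V\big).$$
Thus $\mathbb Ey_\lambda^2=O(\Gamma^2(1+s^2V))$. Averaging over histories and using (10) gives
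$$\mathbb E\langle f,p-q\rangle^2=O\big(\Gamma^2\log(2N(s+1))\big).\qquad∎$$

## 6. Proof of Theorem 6

**Part 1.** Let $Z=\{1,2\}\times\mathbb F_2^{2b}$. Define $H((i,z),(i',z'))$ to be $1$ if $i=i'$, and $(-1)^{z\cdot z'}$ otherwise. The uniform distribution $q$ has $q^THq\le5/8$.

For $M\in\mathbb F_2^{b\times b}$, let $p_M$ be uniform on
$$\{(1,x,Mx):x\in\mathbb F_2^b\}\cup\{(2,M^Ty,y):y\in\mathbb F_2^b\}.$$
Since $x\cdot M^Ty+Mx\cdot y=0$, we have $p_M^THp_M=1$.

For uniform $M$, the vectors $Mx$ with $x\ne0$ are uniform and pairwise independent. The same holds for the vectors $M^Ty$ with $y\ne0$. Bounding the two halves separately gives $\mathbb E_M\langle g,p_M-q\rangle^2=O(2^{-b})$ for every $g\in[-1,1]^Z$. So for every $G$, some $M$ has $\|p_M-q\|_G^2=O(2^{-b})$. By Theorem 5, error $1/8$ requires $s^2=\Omega(2^b)=\Omega(\sqrt{|Z|})$.

**Part 2.** Let the entries of $W$ above the diagonal be independent uniform signs, with any signs on the diagonal. Let $m=\lceil C\log k\rceil$ for a large constant $C$. Hoeffding's inequality and a union bound show that, with probability $1-o(1)$,
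$$|y^TWy'|=O(m^{3/2}\sqrt{\log k})$$
for all $y,y'\in\{0,\pm1\}^k$ with at most $m$ nonzero entries. The convex hull of the vectors $y/m$ is $\{u:\|u\|_1\le1,\ \|u\|_\infty\le1/m\}$.

In round one, run a standard frequency oracle [BS], whose $\ell_\infty$ error is $O(\sqrt{\log k}/s)$. With $O(\log^3k/\varepsilon^2)$ users, it yields $q\in\Delta$ with $\|p-q\|_\infty\le1/m$, with probability $0.9$. Then $(p-q)/2$ lies in the hull above, so
$$|(p-q)^TW(p-q)|=O\big(\sqrt{(\log k)/m}\big)\le1/16 .$$
In round two, ask $O(1/\varepsilon^2)$ new users the query $Wq$. This estimates $\langle Wq,p\rangle$ to within $1/32$ with probability $0.9$. The claim follows from
$$p^TWp=2\langle Wq,p\rangle-q^TWq+(p-q)^TW(p-q).$$

**Part 3.** Given a graph on $k$ vertices, let $A$ be its sign adjacency matrix, with $+1$ on edges and on the diagonal. Take $H$ from Part 1 with $|Z|=\Theta(k^{1/4})$. Give each vertex $x$ an independent uniform label $z_x\in Z$, and set
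$$W_{xx'}=A_{xx'}H(z_x,z_{x'}).$$

If the graph is $G(k,1/2)$, then $W$ is random as in Part 2, and $n^*=O(\log^3k)$ with high probability. If the graph contains a planted clique of size $k^{1/3}$, then with high probability every label occurs in the clique. In that case $H$ is a principal submatrix of $W$, and $n^*=\Omega(k^{1/8})$. The supposed algorithm would distinguish the two cases. ∎
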